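\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pro}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\proofof}[1]{\medskip\noindent{\bf #1.}\ }

\begin{document}

\begin{center}
{\bf WEGNER ESTIMATES AT ALL ENERGIES\\
AND THE CONTINUITY OF THE INTEGRATED DENSITY OF STATES\\
FOR SINGLE-SITE POTENTIALS OF ARBITRARY SIGN}

\bigskip
Claude. Autonomous unpublished manuscript

\bigskip
{\bf Abstract}
\end{center}

\noindent
We prove a Wegner estimate for Anderson-type random Schr\"odinger operators on $L^2(\R^d)$ with no sign condition on the single-site potential $u$. It is linear in the volume and holds in every dimension, at every energy and at every disorder. Any nonzero, continuous, compactly supported $u$ is allowed, and the coupling constants need only have H\"older continuous conditional distributions. It follows that the integrated density of states (IDS) has local modulus of continuity $\exp(-c|\log\epsilon|^{1/d})$. If the periodization $\sum_j u(\cdot-j)$ is nonnegative and positive on a ball, we obtain the optimal estimate that Combes, Hislop and Klopp proved for $u\geq0$. In dimension one, for bounded conditional densities, the IDS is locally Lipschitz continuous for every such $u$, whatever its periodization.

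\section{Introduction and Main Results}

Combes, Hislop and Klopp \cite{CHK} showed that the IDS of an Anderson-type operator is, at all energies, as regular as the distribution of the coupling constants, provided the single-site potential is nonnegative. The sign condition makes the eigenvalues monotone in each coupling constant, and spectral averaging depends on this. Our purpose is to remove it.

We study
\[
H_\omega=H_0+\sum_{j\in\Z^d}\omega_j u_j,\qquad u_j=u(\cdot-j),
\]
on $L^2(\R^d)$, $d\ge1$. Write $\mu_j$ for the law of $\omega_j$ given all the other variables, and put
\[
s(\epsilon)=\sup_{j}\ \operatorname*{ess\,sup}_\omega\ \sup_{t\in\R}\ \mu_j([t,t+\epsilon]).
\]
In \cite{CHK} an expectation stands in place of the essential supremum. The two definitions agree for independent variables. Our hypotheses are the following.

\begin{description}
\item[(H1).] $H_0=(-\ii\nabla-A_0)^2+V_0$, where $A_0$ is real, Lipschitz and $\Z^d$-periodic, and $V_0$ is real and bounded. $V_0$ need not be periodic.
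\item[(H2).] $u$ is real and compactly supported, with $\|u\|_\infty\le1$. For some $u_0>0$ there is a ball on which $u\geq u_0$, or a ball on which $u\le-u_0$.
\item[(H3).] $|\omega_j|\le M$ for some $M\ge1$, and $s(\epsilon)\le C_0\epsilon^\alpha$ for some $0<\alpha\le1$ and all $\epsilon>0$.
\end{description}

After rescaling, every nonzero continuous function of compact support satisfies (H2). In particular, $u$ may have mean zero and arbitrarily small support.

Let $Q_j$ be the unit cube centered at $j\in\Z^d$. Let $\Lambda$ be a cube that is a union of cubes $Q_j$, $j\in\tilde\Lambda$. We impose periodic boundary conditions, so that $\Lambda$ is a torus, and we regard the $u_j$ as translates of $u$ on this torus. The local Hamiltonian is $H_\Lambda=H_0^\Lambda+\sum_{j\in\tilde\Lambda}\omega_ju_j$, and $E_\Lambda(\cdot)$ is its spectral family. Throughout, $I$ is a compact interval, and the side of $\Lambda$ exceeds a constant $L_0$ depending on $I$ and on the model. Our main result is this.

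\begin{theorem}\label{main}
Assume (H1)--(H3). There are $C,c>0$ such that for all $\Lambda$, all $E\in I$ and all $\epsilon\in(0,1]$,
\[
\E\{\Tr E_\Lambda([E-\epsilon,E+\epsilon])\}\le C\exp\big(-c\,|\log\epsilon|^{1/d}\big)\,|\Lambda| .
\]
\end{theorem}

For $\epsilon=\exp(-|\Lambda|^{\sigma})$, $\sigma>0$, the right side is smaller than every inverse power of $|\Lambda|$. This is the kind of bound used in multiscale analysis.

The resolvent estimate behind Theorem \ref{main} also gives the optimal bound in two situations. In the first, the sign condition is moved from $u$ to its periodization $U=\sum_{j\in\Z^d}u_j$.

\begin{theorem}\label{optimal}
Assume (H1)--(H3). Suppose that $U\geq0$, and that $U\geq\kappa>0$ on a ball of radius $r_1$. Then there is $C$ such that for all $\Lambda$, all $E\in I$ and all $\epsilon\in(0,1]$,
\[
\E\{\Tr E_\Lambda([E-\epsilon,E+\epsilon])\}\le C\,s(\epsilon)\,|\Lambda| .
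\]
The condition $U\ge0$ can be weakened to $U\geq-\delta_0\kappa$, where $\delta_0>0$ depends only on $I$, $r_1$, $H_0$, $M$ and the diameter of $\supp u$. One may also replace $U$ by $-U$.
\end{theorem}

For example, one may add $v-v(\cdot-e_1)$ to a continuous single-site potential from \cite{CHK}, where $v$ is any real continuous function of compact support. In the second situation there is no condition on $U$.

\begin{theorem}\label{oned}
Assume (H1)--(H3) with $d=1$, $A_0=0$ and $\alpha=1$. There is $C$ such that for all $\Lambda$, all $E\in I$ and all $\epsilon\in(0,1]$,
\[
\E\{\Tr E_\Lambda([E-\epsilon,E+\epsilon])\}\le C\epsilon\,|\Lambda| .
\]
\end{theorem}

Suppose that the measures $|\Lambda|^{-1}\E\{\Tr E_\Lambda(\cdot)\}$ converge vaguely, as they do for ergodic families. The distribution function $N$ of the limit is the IDS. Passing to the limit in the three theorems gives the following.

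\begin{corollary}
Assume (H1)--(H3) and that the IDS exists. For $E\in I$ and $\epsilon\in(0,1]$,
\[
0\le N(E+\epsilon)-N(E)\le C\exp\big(-c\,|\log\epsilon|^{1/d}\big).
\]
The right side can be replaced by $Cs(\epsilon)$ under the hypotheses of Theorem \ref{optimal}, and by $C\epsilon$ under those of Theorem \ref{oned}.
\end{corollary}

We now compare these results with earlier ones. For $u\geq0$, the periodicity of $V_0$ was removed by Rojas-Molina and Veseli\'c \cite{RV} and by Klein \cite{Klein}; see also \cite{NTTV}. For sign-changing $u$ in the continuum there have been two approaches.

The vector field method of Klopp \cite{Klopp} and of Hislop and Klopp \cite{HK} allows a general continuous $u$ and gives H\"older continuity. It needs a regular density. It applies below the spectrum of $H_0$ and, at weak disorder, in the gaps of $H_0$.

The second approach works at all energies, but only for generalized step functions $u=\sum_k\alpha_kw(\cdot-k)$ with $w\geq0$. Lipschitz bounds were obtained in \cite{V1,KV,V2}. The most general of these assumes that $w$ is bounded below on a unit cube, that $\sum_k\alpha_ke^{\ii k\cdot\theta}$ has no zeros, and that the density has bounded variation. The case of small support with one dominant coefficient is discussed in \cite{CHK}. In \cite{LPTV} the condition on the zeros is dropped, at the price of a higher power of $|\Lambda|$. For bounded $w$ and finitely many $\alpha_k$, Theorem \ref{optimal} asks only that $\sum_k\alpha_k\ne0$.

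For general $u$, at a general energy and in dimension $d\geq2$, the only earlier result that we know of is the deterministic theorem of Bourgain and Klein \cite{BK}. It gives a modulus $|\log\epsilon|^{-c}$ when $d\le3$ and $A_0=0$. We know of no earlier Wegner estimate in this generality, and of no proof that the IDS is continuous when $d\geq4$. In dimension one, H\"older continuity away from a discrete set of energies is due to Damanik, Sims and Stolz \cite{DSS}, who allow singular distributions.

One would like the bound $Cs(\epsilon)|\Lambda|$ for every $u$ in every dimension. We do not prove this. For $d\geq2$ and general $u$, even H\"older continuity remains open. We also do not treat the unbounded backgrounds, the Landau Hamiltonian, or the non-H\"older distributions that \cite{CHK} allows when $u\geq0$.

The idea of the proof is as follows. Suppose that a resonance near the site $j$ is present for many well-separated values of $\omega_j$. The corresponding states are almost orthogonal for the indefinite form $\langle\cdot,u_j\cdot\rangle$. As a result, a large subspace of their span obeys a Caccioppoli inequality, as though its elements solved a single equation. This produces a resonance of high multiplicity that is present for \emph{every} value of $\omega_j$. So a resonance is either unlikely or accompanied by one of much higher multiplicity, and we iterate this alternative.

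Several ingredients are borrowed. The orthogonality relation, and the counting of eigenvalues by the dimension of a nonpositive subspace, come from the theory of Pontryagin spaces \cite{Bognar}. That local solutions have only $O(m^{d-1})$ degrees of freedom up to order $m$ is a key point in \cite{BK}, and Lemma \ref{boost} is a variant of this fact. Section \ref{secopt} follows Wegner's idea \cite{Wegner} of trading the energy for the coupling constants, in a form close to the spectral shift argument of \cite{HKNSV}. Cartan's estimate, which we use in Section \ref{secone}, was applied to non-monotone lattice models in \cite{Bourgain,ESS}.

In Section \ref{secmain} we prove Theorem \ref{main}, assuming a substitute for spectral averaging and three local estimates. The substitute is proved in Section \ref{secave}. Theorems \ref{optimal} and \ref{oned} are proved in Sections \ref{secopt} and \ref{secone}. The appendix, Section \ref{secapp}, contains the local estimates.

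\section{Proof of Theorem \ref{main}}\label{secmain}

We may change the signs of $u$ and $\omega$, relabel the sites, and shrink the ball in (H2). We can therefore assume that $u\geq u_0$ on $2b\subset Q_0$, where $b$ is a ball and $2b$ is its concentric double. Put $b_j=b+j$. Fix $\rho\geq\sqrt d$ with $\supp u\subset B(0,\rho)$, and put
\[
B_j^1=B(j,\rho+1),\qquad B_j^2=B(j,\rho+2).
\]
Let $\hat Q_j$ be the cube of side $3$ centered at $j$. We write $\chi_j$ for the indicator of $Q_j$, and $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$. Inner products are linear in the second argument.

The spectral parameter always satisfies $\re z\in I':=I+[-2,2]$ and $0\le\im z\le1$. We write $R=(H_\Lambda-z)^{-1}$. Constants $C,c$ may change from line to line. They do not depend on $\Lambda$, $z$, $\omega$ or the sites involved.

For a compact operator $T$, let $n(\lambda;T)$ be the number of singular values that are at least $\lambda$. It is the largest dimension of a subspace on which $\|Tf\|\geq\lambda\|f\|$. It is also the codimension of a subspace on which $\|Tf\|<\lambda\|f\|$ for $f\neq0$. Hence
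\begin{equation}\label{weyl}
n(m\lambda;T_1+\dots+T_m)\le n(\lambda;T_1)+\dots+n(\lambda;T_m).
\end{equation}
The next three lemmas hold for every $\omega$ and are proved in the appendix.

\begin{lemma}\label{ucp}
Let $r'>0$. There are $\beta,C>0$ such that for every ball $b'\subset Q_j$ of radius $r'$, every $\psi\in H^2(\Lambda)$ and every $\eta\in(0,1]$,
\[
\|\psi\|_{Q_j}^2\le\eta\|\psi\|_{\hat Q_j}^2+C\eta^{-\beta}\big(\|\psi\|_{b'}^2+\|(H_\Lambda-z)\psi\|_{\hat Q_j}^2\big).
\]
Moreover, an eigenfunction of $H_\Lambda$ cannot vanish on a ball.
\end{lemma}

\begin{lemma}\label{boost}
There are $x_0\geq1$ and $C$ such that for $\im z>0$, $x\geq x_0$ and $m\geq1$,
\[
n(e^x;\chi_jR\chi_{j'})\le Cm^{d-1}+\sum_{Q_{j''}\subset\hat Q_j}n(e^{x+m};\chi_{j''}R\chi_{j'}).
\]
\end{lemma}

\begin{lemma}\label{trace}
The trace norm of $\chi_jE_\Lambda((-\infty,\max I'])$ is at most $C$.
\end{lemma}

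Let $\Omega\supset Q_j$ be a union of unit cubes, and let $w>0$. We call a finite-dimensional space $\mathcal E\subset H^2(\Lambda)$ \emph{$(j,\Omega,w)$-resonant} for an operator $H$ if, for every nonzero $\psi\in\mathcal E$, the function $(H-z)\psi$ vanishes outside $\Omega$ and
\begin{equation}\label{res}
\|(H-z)\psi\|<e^{-2w}\|\psi\|_{b_j},\qquad\|\psi\|_\Omega<e^{w}\|\psi\|_{b_j}.
\end{equation}
When the site $j$ and the variables $(\omega_{j'})_{j'\ne j}$ are fixed, we write $H(t)$ for $H_\Lambda$ with $\omega_j=t$. The following deterministic statement replaces spectral averaging. It is proved in Section \ref{secave}.

\begin{proposition}\label{key}
For each $\lambda>0$ there is $C_\lambda\geq1$ with the following property. Let $t_1,\dots,t_l\in[-M,M]$ have mutual distances at least $\delta\in(0,1]$. Let $\mathcal E_i$ be $(j,\Omega,w)$-resonant for $H(t_i)$, where
\begin{equation}\label{wlarge}
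e^w\geq(C_\lambda l^4/\delta)^{3l}.
\end{equation}
Then for every $t\in[-M,M]$ with $z\notin\sigma(H(t))$,
\[
\sum_{i=1}^l\dim\mathcal E_i\le C_\lambda+2\,n\big(\lambda;\chi_{B_j^2}(H(t)-z)^{-1}\chi_{\Omega\cup B_j^2}\big).
\]
\end{proposition}

Fix $\Lambda$ and $z$ with $\im z>0$. For real $k>0$ and $x\geq x_0$, define
\[
p(k,x)=\max_{j,j'\in\tilde\Lambda}\pro\{n(e^x;\chi_jR\chi_{j'})\geq k\}.
\]
This function is nonincreasing in both arguments. If each of $\Omega,\Omega'$ is covered by $J$ unit cubes, then (\ref{weyl}) gives
\begin{equation}\label{split}
\pro\{n(J^2e^x;\chi_\Omega R\chi_{\Omega'})\geq k\}\le J^2p(k/J^2,x).
\end{equation}

\begin{theorem}\label{tails}
There are $C,\gamma>0$, independent of $\Lambda$ and $z$, such that
\[
p(k,x)\le C\exp\big(-\gamma(kx)^{1/d}\big),\qquad k>0,\ x\geq x_0 .
\]
\end{theorem}

\proofof{Proof}
1. \emph{High multiplicity.} By Lemma \ref{boost}, there is $C_1\geq1$ such that
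\begin{equation}\label{rec1}
p(k,x)\le C_1\,p(k/C_1,x+m)\qquad\text{if }m\geq1\text{ and }k\geq C_1m^{d-1}.
\end{equation}

\noindent
2. \emph{Locating a resonant site.} Take $\beta$ from Lemma \ref{ucp} with $r'$ the radius of $b$. Choose $\theta>0$ with $\max(\theta,\theta\beta)\le1/10$. Then choose an integer $i_0\geq1$ such that
\[
(1+\theta)^{i_0}\geq2^{d+2}J^2,\qquad\text{where }J=2(2i_0+1)^d .
\]
In this step $x$ is larger than a suitable constant.

Suppose $n(e^x;\chi_{j_1}R\chi_{j_2})\geq k$. For $0\le i\le i_0$, let $\Omega_i$ be the union of the unit cubes whose centers lie within sup-distance $i$ of $\{j_1,j_2\}$. There are at most $J$ such cubes. Put
\[
y_i=(1+\theta)^ix,\qquad n_i=n(e^{y_i};\chi_{\Omega_i}R\chi_{\Omega_i}).
\]
Since $n_0\geq k$, either $n_{i_0}\geq k/2$, or $n_i-n_{i+1}\geq k/(2i_0)$ for some $i<i_0$.

By (\ref{split}), the first alternative has probability at most $J^2p(k',x')$, where $k'=k/(2J^2)$ and $x'=y_{i_0}/2$. The choice of $i_0$ gives
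\begin{equation}\label{gain}
x'\geq x,\qquad k'x'\geq2^dkx .
\end{equation}

In the second alternative, there is a subspace $\mathcal F\subset L^2(\Omega_i)$ of dimension at least $k/(2i_0)$ on which $\psi=Rf$ satisfies
\[
\|\psi\|_{\Omega_i}\geq e^{y_i}\|f\|,\qquad\|\psi\|_{\Omega_{i+1}}\le e^{(1+\theta)y_i}\|f\| .
\]
Sum Lemma \ref{ucp} over $Q_j\subset\Omega_i$, with $b'=b_j$ and $\eta=e^{-2\theta y_i}/(2\cdot3^d)$. This gives
\[
\sum_{Q_j\subset\Omega_i}\|\psi\|_{b_j}^2\geq(ce^{1.8y_i}-3^d)\|f\|^2\geq Je^{1.7y_i}\|f\|^2,\qquad f\in\mathcal F .
\]
Hence, for some $j$, we have $\|\psi\|_{b_j}\geq e^{0.85y_i}\|f\|$ on a subspace of dimension at least $(\dim\mathcal F)/J$. Indeed, otherwise a count of codimensions would produce a nonzero $f\in\mathcal F$ violating this inequality for every $j$.

The image of this subspace under $R$ is $(j,\Omega_i,0.4y_i)$-resonant for $H_\Lambda$. We conclude that
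\begin{equation}\label{rec2}
p(k,x)\le J^2p(k',x')+i_0J\,\sup\pro(\mathcal A).
\end{equation}
Here $\mathcal A$ is the event that $H_\Lambda$ has a $(j,\Omega,w)$-resonant space of dimension at least $k''=k/(2i_0J)$. The supremum is over $j$, over sets $\Omega$ made of at most $J$ cubes, and over $w\geq0.4x$. The event $\mathcal A$ is measurable, because the inequalities (\ref{res}) are strict and so define an open set of $\omega$.

\medskip\noindent
3. \emph{Averaging over $\omega_j$.} Let $J'$ be a constant that bounds the number of unit cubes meeting $\Omega\cup B_j^2$, and put $\lambda=J'^2e^{x_0}$. Let $l$ be an integer with $lk''\geq2C_\lambda$, and put $\delta=C_\lambda l^4e^{-w/(3l)}$.

Assume first that $\delta\le1$. Condition on the variables other than $\omega_j$, and consider the set of values $\omega_j\in[-M,M]$ for which $\mathcal A$ occurs. If this set does not contain $l$ points with mutual distances larger than $\delta$, it is covered by $l$ intervals of length $2\delta$. If it does contain such points, then Proposition \ref{key} gives
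\[
n(\lambda;\chi_{B^2_j}R\chi_{\Omega\cup B_j^2})\geq lk''/4
\]
for every value of $\omega_j$. By (H3) and (\ref{split}),
\[
\pro(\mathcal A)\le Cl\delta^\alpha+J'^2p\big(lk''/(4J'^2),x_0\big).
\]
With $C\geq1$, this bound is trivially true when $\delta>1$.

We insert it in (\ref{rec2}). There is thus a constant $C_2\geq1$ such that, for $x\geq C_2$ and every integer $l\geq1$ with $kl\geq C_2$,
\begin{equation}\label{rec3}
p(k,x)\le C_2\Big(p(k',x')+l^5e^{-\alpha x/(8l)}+p(kl/C_2,x_0)\Big).
\end{equation}

\noindent
4. \emph{Closing the recursion.} Put $D=2^dC_1C_2$ and $\gamma=\alpha/(32D)$, and define
\[
S=\sup_{k>0,\,x\geq x_0}p(k,x)\exp\big(\gamma(kx)^{1/d}\big).
\]
This supremum is finite. Indeed, $p(k,x)=0$ if $e^x>1/\im z$. Also $p(k,x)=0$ if $k$ exceeds a bound, depending on $\Lambda$, for the number of eigenvalues within distance $1$ of $\re z$. Since $p(k,x)=p(1,x)$ for $k\le1$, it is enough to consider $k\geq1$. Write $h=(kx)^{1/d}$, and suppose that $h\geq h_0$ for a large constant $h_0$.

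If $x\le h/(2^dC_1)$, then $k\geq2^dC_1h^{d-1}$. We apply (\ref{rec1}) with $m=h$ and obtain
\[
p(k,x)\le C_1p(2^dh^{d-1},x+h)\le C_1Se^{-2\gamma h}.
\]

If $x>h/(2^dC_1)$, then $x\geq C_2$ and $Dx/h\geq1$. Take $l=\lceil Dx/h\rceil$. Then
\[
l\le2Dh^{d-1},\qquad x/l\geq h/(2D),\qquad kl/C_2\geq2^dC_1h^{d-1}.
\]
By (\ref{gain}), $p(k',x')\le Se^{-2\gamma h}$. By (\ref{rec1}) with $m=h$, we have as before $p(kl/C_2,x_0)\le C_1Se^{-2\gamma h}$. We insert these bounds in (\ref{rec3}).

In both cases we arrive at
\[
p(k,x)\le2C_1C_2Se^{-2\gamma h}+Ch^{5d}e^{-2\gamma h}.
\]
Choose $h_0$ so large that also $2C_1C_2e^{-\gamma h_0}\le1/2$. For $h<h_0$ use $p\le1$. Then $S\le e^{\gamma h_0}+S/2+C$, and this bounds $S$ independently of $\Lambda$ and $z$. $\Box$

\proofof{Proof of Theorem \ref{main}}
Let $P=E_\Lambda([E-\epsilon,E+\epsilon])$ and $z=E+\ii\epsilon$. Then $P\le2\epsilon\im R$, and so $\|\chi_jP\|^2\le2\epsilon\|\chi_jR\chi_j\|$. By Lemma \ref{trace},
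\[
\Tr\chi_jP\chi_j\le\|\chi_jP\|\,\|\chi_jP\|_1\le C\min\big\{1,(\epsilon\|\chi_jR\chi_j\|)^{1/2}\big\}.
\]
If $\frac12|\log\epsilon|\geq x_0$, we distinguish whether or not $\|\chi_jR\chi_j\|\geq\epsilon^{-1/2}$, and get
\[
\E\{\Tr\chi_jP\chi_j\}\le C\epsilon^{1/4}+C\,p\big(1,\tfrac12|\log\epsilon|\big).
\]
Now apply Theorem \ref{tails} and sum over $j\in\tilde\Lambda$. For the remaining values of $\epsilon$, Lemma \ref{trace} suffices. $\Box$

\section{A Substitute for Spectral Averaging}\label{secave}

In this section we prove Proposition \ref{key}. We drop the index $j$ from $u_j$, $b_j$, $B_j^1$ and $B_j^2$.

For smooth $\xi\geq0$ and $\mathcal D=-\ii\nabla-A_0$, one has
\[
\re\langle\xi^2\psi,\mathcal D^2\psi\rangle=\|\mathcal D(\xi\psi)\|^2-\||\nabla\xi|\psi\|^2 .
\]
This yields the Caccioppoli inequality
\begin{equation}\label{cacc}
\|\xi\nabla\psi\|^2\le2\re\langle\xi^2\psi,(H(t)-z)\psi\rangle+C\|(\xi+|\nabla\xi|)\psi\|^2,\qquad|t|\le M .
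\end{equation}
It is important below that the first term on the right carries no absolute value.

We first show that approximate solutions belonging to different coupling constants are linearly independent, with a quantitative bound.

\begin{lemma}\label{sep}
Let $t_1,\dots,t_l\in[-M,M]$ have mutual distances at least $\delta\in(0,1]$. Let $\psi_i\in H^2(\Lambda)$ and $f_i=(H(t_i)-z)\psi_i$. Then
\[
\max_i\|\psi_i\|_b\le(Cl^4/\delta)^l\Big(\Big\|\sum_i\psi_i\Big\|_{2b}+\max_i\|f_i\|\Big).
\]
\end{lemma}

\proofof{Proof}
By symmetry it is enough to bound $\psi_l$. For $0\le a\le l$, put
\[
\pi_a(t)=\prod_{i\le a}(t-t_i),\qquad\Psi_a=\sum_i\pi_a(t_i)\psi_i,\qquad F_a=\sum_i\pi_a(t_i)f_i .
\]
Then $\Psi_0=\sum_i\psi_i$, $\Psi_{l-1}=\pi_{l-1}(t_l)\psi_l$ and $\Psi_l=0$. Moreover,
\begin{equation}\label{chain}
(H(t_{a+1})-z)\Psi_a=-u\Psi_{a+1}+F_a,\qquad0\le a<l .
\end{equation}
Take $\zeta\in C_0^\infty(2b)$ with $0\le\zeta\le1$ and $\zeta=1$ on $b$. Put $N_a=\|u^{1/2}\zeta^{2a}\Psi_a\|_{2b}$, and recall that $u_0\le u\le1$ on $2b$. Let $\phi$ be any number larger than $l(2M)^l\max_i\|f_i\|$, so that $\|F_a\|<\phi$.

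Fix $1\le a\le l-1$. By (\ref{chain}) at level $a-1$,
\[
N_a^2=\langle\zeta^{4a}\Psi_a,F_{a-1}\rangle-\langle(H(t_a)-\bar z)\zeta^{4a}\Psi_a,\Psi_{a-1}\rangle .
\]
By (\ref{chain}) at level $a$, we have the pointwise bound
\[
|(H(t_a)-\bar z)\zeta^{4a}\Psi_a|\le\zeta^{4a}\big(u|\Psi_{a+1}|+|F_a|\big)+Cl\zeta^{4a-1}|\nabla\Psi_a|+Cl^2\zeta^{4a-2}|\Psi_a| .
\]
We attach the factor $\zeta^{2a-2}$ to $\Psi_{a-1}$ and use the Cauchy--Schwarz inequality:
\[
N_a^2\le CN_a\phi+N_{a-1}\big(N_{a+1}+C\phi+Cl\|\zeta^{2a+1}\nabla\Psi_a\|+Cl^2N_a\big).
\]
The coefficient of $N_{a+1}$ is exactly $1$, because of the weight $u^{1/2}$ in the norms.

Next, (\ref{cacc}) and (\ref{chain}) give
\[
\|\zeta^{2a+1}\nabla\Psi_a\|^2\le2N_aN_{a+1}+CN_a\phi+Cl^2N_a^2 .
\]
So the gradient term in the previous bracket is at most $l^{-1}N_{a+1}+Cl^3N_a+\phi$. With $\tilde N_a=N_a+\phi$, we obtain
\[
\tilde N_a^2\le\tilde N_{a-1}\big((1+l^{-1})\tilde N_{a+1}+Cl^3\tilde N_a\big).
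\]
The ratios $\varrho_a=\tilde N_a/\tilde N_{a-1}$ therefore satisfy $\varrho_a\le(1+l^{-1})\varrho_{a+1}+Cl^3$. Since $N_l=0$, we have $\varrho_l\le1$. Hence $\varrho_a\le Cl^4$ for all $a$, and $\tilde N_{l-1}\le(Cl^4)^{l-1}\tilde N_0$.

Finally, $N_{l-1}\geq u_0^{1/2}\delta^{l-1}\|\psi_l\|_b$. Let $\phi$ decrease to $l(2M)^l\max_i\|f_i\|$. $\Box$

\proofof{Proof of Proposition \ref{key}}
Let $\sigma\in(0,1)$ be a small number, to be chosen in terms of $\lambda$.

\medskip\noindent
1. \emph{Choice of a sign.} Each $\mathcal E_i$ is the direct sum of a subspace on which $\langle\psi,u\psi\rangle\geq0$ and a subspace on which $\langle\psi,u\psi\rangle\le0$. Keep the sign whose subspaces have the larger total dimension, and call these subspaces $\mathcal E_i'$. Put $t_*=-M$ for the positive sign and $t_*=M$ for the negative sign. Then
\begin{equation}\label{diag}
(t_*-t_i)\langle\psi,u\psi\rangle\le0,\qquad\psi\in\mathcal E_i' .
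\end{equation}
The space $\mathcal G=\mathcal E_1'\times\dots\times\mathcal E_l'$ has dimension at least $\frac12\sum_i\dim\mathcal E_i$. For $(\psi_i)\in\mathcal G$, put
\[
f_i=(H(t_i)-z)\psi_i,\qquad\Psi=\sum_i\psi_i,\qquad F=\sum_if_i,\qquad Y=\max_i\|\psi_i\|_b .
\]
Let $K=(Cl^4/\delta)^l$ be the constant of Lemma \ref{sep}, with $C\geq1$. By (\ref{wlarge}), we can make $K^3e^{-w}$ as small as we wish by taking $C_\lambda$ large. Then Lemma \ref{sep} and (\ref{res}) give
\begin{equation}\label{indep}
Y\le2K\|\Psi\|_{B^2},\qquad\|F\|\le le^{-2w}Y\le\sigma\|\Psi\|_{B^2}.
\end{equation}

\noindent
2. \emph{Almost orthogonality.} By self-adjointness,
\[
\langle\psi_{i'},f_i\rangle-\langle f_{i'},\psi_i\rangle=(t_i-t_{i'})\langle\psi_{i'},u\psi_i\rangle-2\ii\,(\im z)\langle\psi_{i'},\psi_i\rangle .
\]
The $f_i$ are supported in $\Omega$, so by (\ref{res}) the left side has modulus at most $2e^{-w}Y^2$. Taking $i'=i$ gives $(\im z)\|\psi_i\|^2\le e^{-w}Y^2$. Consequently,
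\[
|\langle\psi_{i'},u\psi_i\rangle|\le4\delta^{-1}e^{-w}Y^2,\qquad i\ne i' .
\]
Combining this with (\ref{diag}) and (\ref{indep}), we find for large $C_\lambda$ that
\begin{equation}\label{nonpos}
\re\sum_{i,i'}(t_*-t_i)\langle\psi_{i'},u\psi_i\rangle\le32Ml^2\delta^{-1}K^2e^{-w}\|\Psi\|_{B^2}^2\le\|\Psi\|_{B^2}^2 .
\end{equation}

\noindent
3. \emph{A Caccioppoli inequality for $\Psi$.} We have
\[
(H(t_*)-z)\Psi=\sum_i(t_*-t_i)u\psi_i+F .
\]
Apply (\ref{cacc}) with $\xi\in C_0^\infty(B^2)$ equal to $1$ on $B^1\supset\supp u$. By (\ref{indep}) and (\ref{nonpos}),
\[
\|\Psi\|_{H^1(B^1)}\le C\|\Psi\|_{B^2},
\]
where $C$ does not depend on $l$, $\delta$ or $\sigma$.

The embedding $H^1(B^1)\subset L^2(B^1)$ is compact. So there is a subspace $\mathcal G'\subset\mathcal G$, of codimension bounded in terms of $\sigma$, on which
\begin{equation}\label{inner}
\|\Psi\|_{B^1}\le\sigma\|\Psi\|_{B^2}.
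\end{equation}

\noindent
4. \emph{Cutting out the site.} Let $0\le\varphi\le1$ be smooth, equal to $0$ on $B(j,\rho+\frac13)$, and equal to $1$ outside $B(j,\rho+\frac23)$. Outside $\supp u$ we have $(H(t)-z)\Psi=F$, whatever the value of $t$. Hence
\[
g:=(H(t)-z)\varphi\Psi=\varphi F+[H_0^\Lambda,\varphi]\Psi ,
\]
and $g$ is supported in $\Omega\cup B^1$. Use (\ref{cacc}) with a cutoff that is supported in $B^1\setminus\supp u$ and equals $1$ on $\supp\nabla\varphi$. It gives $\|g\|\le C(\|F\|+\|\Psi\|_{B^1})$. On $\mathcal G'$, (\ref{indep}) and (\ref{inner}) now yield
\[
\|g\|\le C\sigma\|\Psi\|_{B^2},\qquad\|(H(t)-z)^{-1}g\|_{B^2}=\|\varphi\Psi\|_{B^2}\geq(1-\sigma)\|\Psi\|_{B^2}.
\]
Choose $\sigma$ so that $1-\sigma\geq C\sigma\lambda$.

The linear map $(\psi_i)\mapsto g$ is injective on $\mathcal G'$. Indeed, if $g=0$ then $\|\Psi\|_{B^2}=0$. Then $Y=0$ by (\ref{indep}), and every $\psi_i$ vanishes by (\ref{res}). Therefore
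\[
n\big(\lambda;\chi_{B^2}(H(t)-z)^{-1}\chi_{\Omega\cup B^2}\big)\geq\dim\mathcal G' ,
\]
which proves the proposition. $\Box$

\section{The Optimal Wegner Estimate}\label{secopt}

Fix $E\in I$ and $\epsilon\in(0,1]$. Let $f$ be the continuous function that equals $1$ on $[E-\epsilon,E+\epsilon]$, vanishes outside $[E-2\epsilon,E+2\epsilon]$, and is linear on the two remaining intervals.

Fix $j$ and the variables other than $\omega_j$. By Rellich's theorem \cite[Theorem VII.3.9]{Kato}, the eigenvalues of $H(t)$, counted with multiplicity, can be labelled as real analytic functions $\lambda_a(t)$. There are corresponding analytic orthonormal eigenfunctions $\psi_a(t)$, and $\lambda_a'=\langle\psi_a,u_j\psi_a\rangle$. Put
\[
\mathcal K_j=\int_{-M}^M\sum_af(\lambda_a(t))\,|\lambda_a'(t)|\,dt .
\]
This random variable does not depend on $\omega_j$.

\begin{lemma}\label{cross}
Under (H1)--(H3), $\E\{\mathcal K_j\}\le C\epsilon$. If $d=1$, then $\mathcal K_j\le C\epsilon$ for every $\omega$.
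\end{lemma}

\proofof{Proof}
Let $\nu(E')=\sum_{|t|\le M}\dim\ker(H(t)-E')$ be the number of crossings of the level $E'$. A change of variables on each branch gives
\[
\mathcal K_j\le\int f(E')\,\nu(E')\,dE' .
\]
Let $E'\in I'\setminus\sigma(H_\Lambda)$, and take finitely many distinct values $t_i\in[-M,M]$. No eigenfunction vanishes on $b_j$, by Lemma \ref{ucp}. So for $z=E'$ the finite-dimensional spaces $\ker(H(t_i)-E')$ are $(j,Q_j,w)$-resonant for all large $w$.

Let $J$ be the number of unit cubes meeting $B_j^2$. Apply Proposition \ref{key} with $t=\omega_j$ and $\lambda=2J^2e^{x_0}$. The resolvent is norm continuous at $E'$, so (\ref{weyl}) gives
\[
\nu(E')\le C+2\liminf_{m\to\infty}\sum_{j',j''}n\big(e^{x_0};\chi_{j'}(H_\Lambda-E'-\ii/m)^{-1}\chi_{j''}\big).
\]
The sum is over pairs of these $J$ cubes. For each $\omega$, the inequality holds for almost every $E'\in I'$.

By Theorem \ref{tails}, each term of the sum has expectation at most $\sum_{k\geq1}p(k,x_0)\le C$. The first claim now follows from Fatou's lemma and $\int f\le4\epsilon$. If $d=1$, each term is bounded by a constant, as one sees by letting $m\to\infty$ in Lemma \ref{boost}. $\Box$

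\medskip
The next result is an optimal averaging estimate, valid with no sign condition.

\begin{proposition}\label{avg}
Under (H1)--(H3), $\E\{|\Tr u_jf(H_\Lambda)|\}\le Cs(\epsilon)$.
\end{proposition}

\proofof{Proof}
Put
\[
g(t)=\Tr u_jf(H(t))=\sum_af(\lambda_a(t))\lambda_a'(t),
\]
so that $\int_{-M}^M|g|\le\mathcal K_j$. We claim that the total variation of $g$ on $[-M,M]$ is at most $C$.

Write $f=f_1-f_2$, where each $f_i$ is continuous and nonincreasing, takes values in $[0,1]$, and vanishes above $E+2$. The function $\Phi_i(\lambda)=\int_\lambda^\infty f_i$ is a superposition, with positive weights, of the functions $(\mu-\lambda)_+$. Moreover,
\[
\Tr(\mu-H(t))_+=\sup_P\Tr P(\mu-H(t))P ,
\]
where $P$ runs over the finite rank orthogonal projections with range in $H^2(\Lambda)$. This is a supremum of affine functions of $t$. Hence $\Tr\Phi_i(H(t))$ is convex in $t$, and its derivative $-\Tr u_jf_i(H(t))$ is monotone. By Lemma \ref{trace}, the derivative is also bounded by $C$. This proves the claim.

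Divide $[-M,M]$ into intervals $T_m$ with lengths in $[\epsilon/2,\epsilon]$. On each of them,
\[
\sup_{T_m}|g|\le\frac2\epsilon\int_{T_m}|g|+\operatorname{Var}_{T_m}g .
\]
Therefore, almost surely,
\[
\int|g|\,d\mu_j\le s(\epsilon)\sum_m\sup_{T_m}|g|\le s(\epsilon)\big(2\epsilon^{-1}\mathcal K_j+C\big).
\]
Take expectations and use Lemma \ref{cross}. $\Box$

\proofof{Proof of Theorem \ref{optimal}}
The ball on which $U\geq\kappa$ contains a ball of radius $c\min(r_1,1)$ that lies in a single unit cube. Let $\mathcal O$ be the union of its lattice translates.

Let $\psi$ be a normalized eigenfunction of $H_\Lambda$ with eigenvalue $z\in I'$. Summing Lemma \ref{ucp} over $j$ with $\eta=3^{-d}/2$ gives $1\le C_3\|\psi\|_{\mathcal O}^2$. This is a scale-free unique continuation estimate of the type proved in \cite{RV,Klein}. The constant $C_3$ depends only on $I$, $r_1$, $A_0$ and a bound for the total potential.

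If $U\geq-\delta_0\kappa$ with $\delta_0=1/(2C_3)$, then $\langle\psi,U\psi\rangle\geq\kappa/(2C_3)$. Hence
\[
\Tr E_\Lambda([E-\epsilon,E+\epsilon])\le\frac{2C_3}\kappa\Tr Uf(H_\Lambda)\le\frac{2C_3}\kappa\sum_{j\in\tilde\Lambda}|\Tr u_jf(H_\Lambda)| .
\]
Proposition \ref{avg} completes the proof. The same argument applies to $-U$. $\Box$

\section{The Lipschitz Estimate in One Dimension}\label{secone}

We now take $d=1$, $A_0=0$ and $\alpha=1$. Then the measures $\mu_j$ have densities bounded by $C_0$. Lemma \ref{cross} controls the eigenvalues that move as the coupling constants vary. We show that it is very unlikely for a solution to be insensitive to several coupling constants at once.

\begin{lemma}\label{nondeg}
Let $W_0>0$. There are $C,\vartheta>0$ with the following property. Let $W$ be real with $|W|\le W_0$. Let $\phi_t$ solve $-\phi''+(W+tu)\phi=0$ on $[-\rho,\rho]$, with Cauchy data at $-\rho$ given by a fixed unit vector in $\R^2$. Then $q(t)=\int u\phi_t^2$ satisfies
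\[
\big|\{t\in[-M,M]:|q(t)|\le\eta\}\big|\le C\eta^\vartheta,\qquad\eta>0 .
\]
\end{lemma}

\proofof{Proof}
The function $q$ is entire. It is bounded on each disc, uniformly in $W$ and the Cauchy data.

We first show that $q\not\equiv0$. Write $\phi_t=r\sin\Theta$ and $\phi_t'=r\cos\Theta$. The identity $(\phi\,\partial_t\phi'-\phi'\partial_t\phi)'=u\phi^2$ shows that $q=-r^2\partial_t\Theta$ at the point $\rho$. As $t\to-\infty$, the number of zeros of $\phi_t$ in $b$ tends to infinity, by Sturm comparison. Since $\Theta$ crosses multiples of $\pi$ only upwards, $\Theta(\rho)\to\infty$. Thus $\Theta(\rho)$ is not constant in $t$, and $q\not\equiv0$.

The admissible $W$ form a weak-$*$ compact set. The Volterra equation for $\phi_t$ shows that $q$ depends continuously on $W$ and on the data, locally uniformly in $t$. Hence $\max_{|t|\le1}|q|\geq c>0$ uniformly.

By Jensen's formula, $q$ then has at most a fixed number of zeros $t_1,\dots,t_n$ in $|t|\le4M$. After dividing them out, Harnack's inequality gives $|q(t)|\geq c\prod_i|t-t_i|$ on $[-M,M]$. This implies the assertion, which is a case of Cartan's estimate. $\Box$

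\proofof{Proof of Theorem \ref{oned}}
Take $W_0$ to bound $|V_0|+\sum_j|\omega_ju_j|+\max_{E'\in I'}|E'|$. Fix integers $\ell>2\rho$ and $K$ with $(K-1)\vartheta\geq5$. From now on, constants may depend on $K$. Given $j$, consider the sites $j_i=j+i\ell$, $1\le i\le K$. The supports of the $u_{j_i}$ are disjoint, and they are ordered from left to right in the interval $X=[j-1,j_K+\rho]$. We take $L_0$ so large that $X$ and these supports are embedded in the torus.

\medskip\noindent
1. Define
\[
\Gamma_m=\min\ \max_{1\le i\le K}|\langle\phi,u_{j_i}\phi\rangle| .
\]
The minimum is over $E'\in I'$, over $\omega_{j_m}\in[-M,M]$, and over the real solutions of $(H_\Lambda-E')\phi=0$ on $X$ whose Cauchy data at $j-1$ have length one. Thus $\Gamma_m$ does not depend on $\omega_{j_m}$. We claim that $\E\{\Gamma_m^{-1}\}\le C$.

The minimum is over three real parameters, and $\langle\phi,u_{j_i}\phi\rangle$ is Lipschitz in them. Let $0<\eta<1$, and take an $\eta$-net of the parameters with at most $C\eta^{-3}$ points. If $\Gamma_m\le\eta$, then at some point of the net all the events
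\[
\mathcal A_i=\{|\langle\phi,u_{j_i}\phi\rangle|\le C\eta\},\qquad i\ne m,
\]
occur.

Fix a point of the net. The event $\mathcal A_i$ does not depend on $\omega_{j_{i'}}$ for $i'>i$. The Cauchy data of $\phi$ at $j_i-\rho$ do not depend on $\omega_{j_i}$, and their length is bounded below. By Lemma \ref{nondeg}, the probability of $\mathcal A_i$ given all variables other than $\omega_{j_i}$ is at most $C\eta^\vartheta$. Removing the events one at a time from the right, we obtain
\[
\pro\{\Gamma_m\le\eta\}\le C\eta^{(K-1)\vartheta-3}\le C\eta^2 .
\]
This proves the claim.

\medskip\noindent
2. Every real eigenfunction $\psi$ of $H_\Lambda$ with eigenvalue in $I'$ satisfies
\[
\|\psi\|_{Q_j}^2\le C\sum_{i=1}^K\Gamma_i^{-1}|\langle\psi,u_{j_i}\psi\rangle| .
\]
Let $P_\lambda$ be the eigenprojections of $H_\Lambda$, and put $G_{j'}=\sum_\lambda f(\lambda)\|P_\lambda u_{j'}P_\lambda\|_1$. Summing over a real orthonormal basis of eigenfunctions gives
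\[
\Tr\chi_jf(H_\Lambda)\le C\sum_{i=1}^K\Gamma_i^{-1}G_{j_i}.
\]
The eigenvalues of $P_\lambda u_{j'}P_\lambda$ on the range of $P_\lambda$ are the derivatives in $\omega_{j'}$ of the analytic branches through $\lambda$. Hence $\int_{-M}^MG_{j'}\,d\omega_{j'}=\mathcal K_{j'}$. By Lemma \ref{cross} and step 1,
\[
\E\{\Gamma_i^{-1}G_{j_i}\}\le C_0\,\E\{\Gamma_i^{-1}\mathcal K_{j_i}\}\le C\epsilon .
\]
Summing over $i$ and over $j\in\tilde\Lambda$ proves the theorem. $\Box$

\section{Appendix: Local Elliptic Estimates}\label{secapp}

Let $B_a$ denote the ball of radius $a$ centered at the origin. Rescale a ball of radius $r\le1/4$ in $\Lambda$ to $B_1$. The equation $(H_\Lambda-z)\psi=f$ becomes
\[
\Delta\psi=\mathcal V\psi-r^2f,\qquad\mathcal V=\mathbf a_1\cdot\nabla+a_0,\qquad\|\mathbf a_1\|_\infty+\|a_0\|_\infty\le Cr .
\]
We take $r$ to be a sufficiently small constant.

For $d\geq2$ we use a classical Carleman estimate with a power weight. For $\tau\in\{\frac52,\frac72,\dots\}$, put
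\[
\|v\|_\tau^2=\int|v|^2|x|^{-2\tau-d}\,dx,\qquad[v]_\tau=\|v\|_\tau+\|\nabla v\|_{\tau-1}.
\]
Write $|x|=e^s$ and $v=e^{\tau s}\tilde v$. Take the Fourier transform of $\tilde v$ in $s$, and expand in spherical harmonics. In degree $k$, the operator $|x|^2\Delta$ becomes multiplication by
\[
(\tau+\ii\xi-k)(\tau+\ii\xi+k+d-2).
\]
The first factor has modulus at least $1/2$, and the second at least $(\tau+k+|\xi|)/2$. Division by this symbol therefore defines a linear operator $T_\tau$ with
\begin{equation}\label{carl}
\Delta T_\tau g=g\ \text{ in }\R^d\setminus\{0\},\qquad[T_\tau g]_\tau\le C\|g\|_{\tau-2},
\end{equation}
where $C$ depends only on $d$. Moreover, $T_\tau\Delta v=v$ for $v\in H^2$ with compact support in $\R^d\setminus\{0\}$. With the norms taken over $B_1$, we also have
\begin{equation}\label{pert}
\|\mathcal Vv\|_{\tau-2}\le Cr[v]_\tau .
\end{equation}

\proofof{Proof of Lemma \ref{ucp}}
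For $d=1$ both assertions follow from Gronwall's inequality, so let $d\geq2$. Apply (\ref{carl}) to $\Delta(\zeta\psi)$, where $\zeta$ is supported in $\{\frac1{12}\le|x|\le\frac78\}$ and equals $1$ on $\{\frac18\le|x|\le\frac34\}$. The term $\mathcal V(\zeta\psi)$ is absorbed by (\ref{pert}). The gradients in the commutator terms are bounded by (\ref{cacc}). Comparing the weights gives
\[
\|\psi\|_{B_{1/2}}\le C(2/3)^\tau\|\psi\|_{B_1}+C\,6^\tau\big(\|\psi\|_{B_{1/4}}+\|f\|_{B_1}\big).
\]
A suitable choice of $\tau$ then gives, for each $\eta\in(0,1]$,
\begin{equation}\label{three}
\|\psi\|_{B_{1/2}}\le\eta\|\psi\|_{B_1}+C\eta^{-5}\big(\|\psi\|_{B_{1/4}}+\|f\|_{B_1}\big).
\end{equation}

We return to the original scale, with $r\le r'$. Join the center of $b'$ to any point of $Q_j$ by a bounded number of steps inside $Q_j$, each of length at most $r/4$. Apply (\ref{three}) at each step. A composition of inequalities of this form has the same form, with a larger power of $\eta^{-1}$. Covering $Q_j$ by finitely many balls of radius $r/2$ proves the first assertion.

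If $f=0$ and $\psi$ vanishes on $B_{1/4}$, then (\ref{three}) shows that $\psi$ vanishes on $B_{1/2}$. The second assertion follows, since $\Lambda$ is connected. $\Box$

\proofof{Proof of Lemma \ref{boost}}
1. \emph{Homogeneous solutions.} We claim that the space of solutions $h\in H^1(B_1)$ of $\Delta h=\mathcal Vh$ has a subspace of codimension at most $C\tau^{d-1}$ on which
\begin{equation}\label{compact}
\|h\|_{B_{1/2}}\le C\tau^{1/2}2^{-\tau}\|h\|_{H^1(B_1)}.
\end{equation}
For $d=1$ the solution space has dimension two, and we take the zero subspace. Let $d\geq2$.

Let $\mathcal Ng$ be the Newtonian potential of a function $g$ on $B_1$, so that $\Delta\mathcal Ng=g$. Let $\mathcal Y\subset H^1(B_1)$ be the Banach space with norm $[\,\cdot\,]_\tau$. For small $r$, independently of $\tau$, the operator $\mathcal{NV}$ has norm at most $1/2$ on $H^1(B_1)$. By (\ref{carl}) and (\ref{pert}), the same is true of $T_\tau\mathcal V$ on $\mathcal Y$.

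Let $\mathcal P$ be the space of harmonic polynomials of degree less than $\tau$. Its dimension is at most $C\tau^{d-1}$. If $g$ is supported in $B_1$ and $\|g\|_{\tau-2}<\infty$, then
\begin{equation}\label{poly}
T_\tau g-\mathcal Ng\in\mathcal P .
\end{equation}
Indeed, this function lies in $H^1_{\rm loc}(\R^d)$ and is harmonic away from the origin, so it is harmonic on $\R^d$. Its norm $\|\cdot\|_\tau$ over $\{|x|>2\}$ is finite, which excludes homogeneous components of degree greater than $\tau$.

Now let $h$ be a solution. The function $(1-\mathcal{NV})h$ is harmonic in $B_1$. Write it as $q+q'$, where $q\in\mathcal P$ and $q'$ contains only degrees greater than $\tau$. For a homogeneous harmonic polynomial of degree $k>\tau$, the ratio of $\|\cdot\|_\tau^2$ to $\|\cdot\|_{B_1}^2$ is $(2k+d)/(2k-2\tau)\le C\tau$. The same computation applies to its gradient. By orthogonality,
\[
[q']_\tau\le C\tau^{1/2}\|h\|_{H^1(B_1)}.
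\]
Put $\tilde h=(1-T_\tau\mathcal V)^{-1}q'\in\mathcal Y$. By (\ref{poly}),
\[
(1-\mathcal{NV})(h-\tilde h)=q-(T_\tau-\mathcal N)\mathcal V\tilde h\in\mathcal P .
\]
The right side is linear in $h$, so it vanishes on a subspace of codimension at most $\dim\mathcal P$. On that subspace $h=\tilde h$. Since $\|\tilde h\|_{B_{1/2}}\le2^{-\tau}[\tilde h]_\tau\le2^{1-\tau}[q']_\tau$, this proves (\ref{compact}).

\medskip\noindent
2. \emph{The resolvent.} Let $f\in L^2(Q_{j'})$ and $\psi=Rf$. Cover $Q_j$ by a fixed number of balls $B(y,r/2)$ with $y\in Q_j$. For small $r$, the form of $H_\Lambda-z$ is coercive on $H_0^1(B(y,2r))$. So the Dirichlet problem $(H_\Lambda-z)\psi_y=f$ on $B(y,2r)$ has a solution, linear in $f$, with $\|\psi_y\|_{H^1}\le C\|f\|$.

The function $h_y=\psi-\psi_y$ solves the homogeneous equation. By (\ref{cacc}),
\[
\|h_y\|_{H^1(B(y,r))}\le C\big(\|\psi\|_{\hat Q_j}+\|f\|\big).
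\]
Apply step 1 on each ball $B(y,r)$. For $f$ in a subspace of codimension at most $C\tau^{d-1}$, we get
\[
\|\psi\|_{Q_j}\le C_4\|f\|+C_4\tau^{1/2}2^{-\tau}\|\psi\|_{\hat Q_j}.
\]
Choose $x_0\geq1$ with $e^{x_0}\geq2C_4$. Choose $\tau\le Cm$ with $C_4\tau^{1/2}2^{-\tau}\le e^{-m}/(2\cdot3^d)$. On this subspace, and for $x\ge x_0$, the inequality $\|\psi\|_{Q_j}\geq e^x\|f\|$ implies $\|\psi\|_{\hat Q_j}\geq3^de^{x+m}\|f\|$. Hence
\[
n(e^x;\chi_jR\chi_{j'})\le Cm^{d-1}+n\big(3^de^{x+m};\chi_{\hat Q_j}R\chi_{j'}\big),
\]
and (\ref{weyl}) finishes the proof. $\Box$

\proofof{Proof of Lemma \ref{trace}}
The potential is bounded. By the diamagnetic inequality, the kernel of $e^{-H_\Lambda}$ is dominated by a constant times the free heat kernel of the torus. This gives the Hilbert--Schmidt bounds
\[
\|\chi_je^{-H_\Lambda}\chi_{j'}\|_2\le Ce^{-\operatorname{dist}(j,j')},\qquad\|\chi_{j'}e^{-H_\Lambda}\|_2\le C .
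\]
Summing over $j'$, we find $\|\chi_je^{-2H_\Lambda}\|_1\le C$. The operator $e^{2H_\Lambda}E_\Lambda((-\infty,\max I'])$ is uniformly bounded, and the lemma follows. $\Box$

\end{document}
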